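# On uniqueness of the inverse electromagnetic scattering problem for anisotropic media with unknown interfaces and embedded obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a fully anisotropic electromagnetic medium from far-field data at one frequency. If the permeability is known, for instance if the medium is nonmagnetic, the data determine every piecewise analytic permittivity tensor, together with its interfaces and the embedded perfect conductors. The tensor may be complex and non-symmetric, no generic condition is needed, and there is no gauge freedom. If both tensors are unknown, symmetric and analytic, they are determined up to one diffeomorphism, under an explicit birefringence condition at one boundary point. We also determine the shape of an anisotropic scatterer with unknown contents, without any definiteness of the contrast. The proofs combine currents that concentrate at an interface with an interior transmission problem in a small domain behind it.

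## 1. Introduction

This paper deals with the determination of an anisotropic medium, and of obstacles buried in it, from scattered electromagnetic waves. The question arises in the imaging of crystals, fibre composites, biological tissue and layered rock, whose response depends on the direction of the electric field.

Let $k>0$ be the wave number. Throughout, the dot product on $\mathbb C^3$ is bilinear. A *scatterer* is a triple $(\varepsilon,\mu,K)$. The permittivity $\varepsilon$ is a bounded complex $3\times3$ matrix function and the permeability $\mu$ is a bounded real symmetric one. Both equal $I$ outside a compact set, and for some $c>0$
$$
\operatorname{Re}(\bar v\cdot\varepsilon v)\ge c|v|^2,\qquad \operatorname{Im}(\bar v\cdot\varepsilon v)\ge0,\qquad \bar v\cdot\mu v\ge c|v|^2\qquad(v\in\mathbb C^3).
$$
The perfect conductor $K$ is the closure of a bounded Lipschitz open set, possibly empty, with connected complement. An incident wave $E^i=pe^{ikx\cdot d}$, with $d\in\mathbb S^2$ and $p\cdot d=0$, produces the total field $E=E^i+E^s$ satisfying
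$$
\begin{cases}
LE:=\operatorname{curl}\mu^{-1}\operatorname{curl}E-k^2\varepsilon E=0&\text{in }\mathbb R^3\setminus K,\\
\nu\times E=0&\text{on }\partial K,\\
\operatorname{curl}E^s\times x-ik|x|E^s\to0&\text{as }|x|\to\infty.
\end{cases}\tag{1.1}
$$
The scattered field has the expansion $E^s=|x|^{-1}e^{ik|x|}\{E_\infty(\hat x;d,p)+O(|x|^{-1})\}$, where $\hat x=x/|x|$. The inverse problem is to find $(\varepsilon,\mu,K)$ from $E_\infty$ at a fixed $k$.

There is a well-known obstruction. For an orientation-preserving change of variables $F$, set
$$
F_*\varepsilon=\frac{DF\,\varepsilon\,DF^T}{\det DF}\circ F^{-1},\qquad F^*E=DF^T(E\circ F).\tag{1.2}
$$
Then $E$ solves the equation for $(F_*\varepsilon,F_*\mu)$ exactly when $F^*E$ solves it for $(\varepsilon,\mu)$. If $F$ is the identity outside the scatterer, the data do not change. Two questions follow. Is this the only obstruction? Is $\varepsilon$ determined outright when $\mu$ is known?

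For isotropic media, uniqueness goes back to Colton and Päivärinta [6] and to Ola, Päivärinta and Somersalo [18]. Caro and Zhou [3] reduced the regularity, and Joshi and McDowall [9] recovered all derivatives at the boundary. Anisotropic results have required $\varepsilon$ to be a scalar multiple of $\mu$. This is the case in the work of Kenig, Salo and Uhlmann [10] at a fixed frequency, and in that of Kurylev, Lassas and Somersalo [13] in the time domain. Such media are not birefringent. In particular, the assumption excludes every nonmagnetic anisotropic medium.

Without that assumption, the known results concern the boundary. Cakoni and Colton [2] determined the support of an anisotropic scatterer under a definiteness condition on the contrast. For real tensors, Holman and Torega [7] recovered the tangential parts of the two associated metrics at the boundary, and obtained conditional results on the normal components and higher derivatives. For the scalar conductivity equation, the analytic problem was solved in [12, 15, 16], and the smooth anisotropic problem in the recent preprints [19]. These results involve a single metric at zero frequency, whereas (1.1) couples two metrics. We are not aware of an interior uniqueness theorem at a fixed frequency for general tensors $\varepsilon$ not proportional to $\mu$, even with analytic coefficients.

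Theorem 3.4 answers the second question for all piecewise analytic media. It answers the first for analytic media that are birefringent in the sense of Assumption 3.3. It also removes the definiteness condition from the determination of the support, for coefficients that are smooth near its boundary.

The method comes from Wu and Yang [21], who develop an idea of Yang, Zhang and Zhang [22] and the singular sources of Isakov [8] and Kirsch and Kress [11]. One lets sources approach an interface and computes the singular part of the resulting fields. The fields of two scatterers with the same data then solve an interior transmission problem in a small domain behind the interface, so deeper structure plays no role.

In [21] that problem is well posed because the contrast has a sign. Our contrast has none, and we use only the Green identity of the problem. We also replace point sources by oscillating currents, in the spirit of Kohn and Vogelius [12]. The main new observation is that these currents generate a *plane* of electric fields for each tangential frequency. Electrostatics sees only one line in this plane, which is the origin of its gauge freedom. The whole plane detects every difference of permittivities (Lemmas 2.3 and 2.4). The use of subanalytic partitions follows [4], and the final continuation of a local isometry follows [14, 15].

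Section 2 constructs the singular solutions and analyses their leading terms. Section 3.1 treats the local interior transmission problem, and Section 3.2 contains the uniqueness theorem.

## 2. Singularity analysis

We write $L^T$ for the operator with $\varepsilon$ replaced by $\varepsilon^T$. Fix an open ball $B_0$ that compactly contains the scatterers under consideration, and put $U=\mathbb R^3\setminus\overline{B_0}$. A *current* is a field $J\in L^2$ with bounded support.

We use the standard theory of the direct problem [5, 17]. By the Helmholtz decomposition and the compactness theorem of [20], the problem $LE=J$, with the boundary and radiation conditions in (1.1), is Fredholm of index zero. We call the scatterer *well posed* if this problem has at most one solution. Then the transposed problem is well posed too. The solution operators $\mathcal R$ and $\mathcal R^T$ satisfy
$$
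\|\mathcal RJ\|_{H(\operatorname{curl},B\setminus K)}\le C_B\|J\|_{L^2},\qquad \int J'\cdot\mathcal RJ=\int J\cdot\mathcal R^TJ',\tag{2.1}
$$
where $B$ is any ball containing $B_0$ and the support of $J$.

**Definition 2.1.** A scatterer is *piecewise analytic* if there is a compact subanalytic set $\Sigma\supset\partial K$, of dimension at most two, with the following property. On each component of $\mathbb R^3\setminus(\Sigma\cup K)$, the tensors $\varepsilon$ and $\mu$ are restrictions of functions that are real-analytic near the closure of that component.

This includes polyhedral partitions and curved interfaces with edges and corners. By stratification [1], there is a closed set $\Sigma'\subset\Sigma$, consisting of finitely many points and curves, outside which $\Sigma$ is an analytic surface. Removing $\Sigma'$ does not disconnect any domain. The set $\Sigma$ may always be enlarged, and we take $B_0\supset\Sigma$.

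**Lemma 2.2.** *For a piecewise analytic scatterer, solutions of $LE=0$ are analytic off $\Sigma$. If $G\subset\mathbb R^3\setminus(K\cup\Sigma')$ is a domain, a solution in $G$ that vanishes on a nonempty open subset vanishes in $G$. The same holds for $L^T$, and the scatterer is well posed.*

*Proof.* Since $\operatorname{div}\varepsilon E=0$, we have $LE-\bar\varepsilon^T\nabla\operatorname{div}\varepsilon E=0$ off $\Sigma$. The principal symbol of this system has the Hermitian form
$$
\overline{(\xi\times v)}\cdot\mu^{-1}(\xi\times v)+|\xi\cdot\varepsilon v|^2 .
$$
It is positive definite because $\xi\cdot\varepsilon\xi\ne0$ for real $\xi\neq0$. Solutions of analytic elliptic systems are analytic, so $E$ is analytic off $\Sigma$.

Suppose $E$ vanishes on one side of $\Sigma$ near a point of $\Sigma\setminus\Sigma'$. Then it is also a weak solution for the coefficients continued analytically from the other side. Hence it is analytic near that point and vanishes there. This proves unique continuation in $G$. Finally, a radiating solution with $J=0$ vanishes in $U$ by Green's formula and Rellich's lemma, and therefore vanishes almost everywhere. ∎

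We next study the problem with frozen coefficients. Let $\nu=e_3$, $\xi=(\cos\theta,\sin\theta,0)$, $\eta=\nu\times\xi$ and $\zeta=i\xi-\nu$. Call a constant matrix $A$ *accretive* if $\operatorname{Re}\bar v\cdot Av>0$ for $v\ne0$. We write $A_{\xi\nu}=\xi\cdot A\nu$, and similarly for the other components.

The polynomial $p\mapsto(i\xi-p\nu)\cdot A(i\xi-p\nu)$ has no purely imaginary root. By deforming $A$ to $I$, its roots satisfy $\operatorname{Re}p_+>0>\operatorname{Re}p_-$. They are analytic in $\theta$. Set
$$
a(A,\xi)=i\xi-p_+\nu,\qquad Z(A,\xi)=-\nu\cdot Aa .
$$
For $u=e^{a\cdot x}$, integration by parts gives $Z=\int_0^\infty\overline{\nabla u}\cdot A\nabla u\,dx_3$. Thus $\operatorname{Re}Z>0$. From the sum and product of the roots,
$$
Z=A_{\nu\nu}p_+-iA_{\nu\xi}=iA_{\xi\nu}-A_{\nu\nu}p_-=q+\sigma\cdot\xi,\tag{2.2}
$$
where $\sigma$ is the fixed horizontal vector with $\sigma\cdot\xi=\frac i2(A_{\xi\nu}-A_{\nu\xi})$, and
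$$
q=\tfrac12A_{\nu\nu}(p_+-p_-),\qquad q^2=A_{\nu\nu}A_{\xi\xi}-\tfrac14(A_{\xi\nu}+A_{\nu\xi})^2 .
$$
Since $p_\pm(-\xi)=-p_\mp(\xi)$, the function $q$ is even in $\xi$, and $Z(A^T,-\xi)=Z(A,\xi)$. We shall use the following fact twice:
$$
\text{if }q\text{ is a rational function of }e^{i\theta},\text{ then it is constant.}\tag{2.3}
$$
Indeed, $q^2$ is a trigonometric polynomial of degree at most two. A rational $q$ is therefore a trigonometric polynomial of degree at most one, and it is $\pi$-periodic.

For two accretive matrices, put $a=a(A_1,\xi)=i\xi-p\nu$ and $a'=a(A_2^T,-\xi)=-i\xi-p'\nu$. Using $a+a'=-(p+p')\nu$ and $a\cdot A_1a=a'\cdot A_2a'=0$, we obtain
$$
a'\cdot(A_1-A_2)a=(p+p')\big(Z(A_1,\xi)-Z(A_2,\xi)\big).\tag{2.4}
$$

Let $\mathcal S(A,\xi)$ be the space of profiles $W(s)$, $s\ge0$, decaying exponentially with all derivatives, for which $E=e^{i\xi\cdot x}W(x_3)$ solves
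$$
\operatorname{curl}\operatorname{curl}E=0,\qquad\operatorname{div}AE=0 .
$$
This space is invariant under $d/ds$ and contains $ae^{-p_+s}$. Let $V(A,\xi)=\{W(0):W\in\mathcal S(A,\xi)\}$.

**Lemma 2.3.** *The spaces $\mathcal S(A,\xi)$ and $V(A,\xi)$ have dimension two, and*
$$
V(A,\xi)=\{W\in\mathbb C^3:\ \zeta\cdot(A+Z)W=0\}.\tag{2.5}
$$
*No nonzero vector belongs to $V(A,\xi)$ for every $\xi$.*

*Proof.* A decaying curl-free field is the gradient of a decaying potential. Hence $\operatorname{curl}E$ is the gradient of a decaying harmonic function, that is, a multiple of $\zeta e^{\zeta\cdot x}$. Since $\zeta\times\eta=-i\zeta$, we can write $E=c\eta e^{\zeta\cdot x}+\nabla(e^{i\xi\cdot x}v(x_3))$. The divergence equation becomes
$$
A_{\nu\nu}(\partial_s+p_+)(\partial_s+p_-)v=-c\,(\zeta\cdot A\eta)e^{-s}.
$$
For decaying $v$ this is equivalent to $v'+p_+v=c\kappa e^{-s}$, where $\kappa=\zeta\cdot A\eta/(A_{\nu\nu}(1-p_-))$. Thus $c$ and $v(0)$ are free, and $V$ has the basis $a$, $\eta+\kappa\nu$.

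From $\zeta=a+(p_+-1)\nu$ we get $\zeta\cdot Aa=-(p_+-1)Z=-Z\,\zeta\cdot a$. From (2.2) we get $\zeta\cdot(A+Z)\nu=A_{\nu\nu}(p_--1)\ne0$. So both basis vectors satisfy the nontrivial equation in (2.5), which proves (2.5).

Suppose that $W=w+c\nu\ne0$, with $w$ horizontal, lies in every $V(A,\xi)$. Put $Y=-AW$, with horizontal part $Y_t$. Then
$$
iY_t\cdot\xi-Y_\nu=(q+\sigma\cdot\xi)(iw\cdot\xi-c)\qquad\text{for all }\xi .
$$
Thus $q$ is rational, and hence constant by (2.3). Comparing odd and even parts gives
$$
Y_t=qw+ic\sigma,\qquad Y_\nu=qc-i(\sigma\cdot\xi)(w\cdot\xi).
$$
Also $\operatorname{Re}q>0$, by averaging $\operatorname{Re}Z>0$ over $\theta$.

If $\sigma=0$ or $w=0$, then $\bar W\cdot Y=q|W|^2$. Otherwise the product $(\sigma\cdot\xi)(w\cdot\xi)$ can be constant only if $w\cdot\xi=\gamma e^{\pm i\theta}$ and $\sigma\cdot\xi=\beta e^{\mp i\theta}$. In that case $\bar w\cdot\sigma=0$ and $|w|^2=2|\gamma|^2$, and $\operatorname{Re}Z>0$ gives $\operatorname{Re}q>|\beta|$. Moreover,
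$$
\bar W\cdot Y=q|W|^2-i\bar c\beta\gamma,\qquad|c\beta\gamma|\le|\beta||W|^2 .
$$
In every case $\operatorname{Re}\bar W\cdot Y>0$, which contradicts the accretivity of $A$. ∎

**Lemma 2.4.** *Let $A_1,A_2$ be accretive and $H\in\mathbb C^{3\times3}$. Write $V(\xi)=V(A_1,\xi)$ and $V'(\xi)=V(A_2^T,-\xi)$. Each of the following conditions implies $H=0$.*

*(a) $W'\cdot HW=0$ for all $\xi$, all $W\in V(\xi)$ and all $W'\in V'(\xi)$.*

*(b) $A_1$ and $A_2$ are symmetric and have the same nonconstant function $q$, and $W'\cdot Ha(A_1,\xi)=0$ for all $\xi$ and all $W'\in V'(\xi)$.*

*Proof.* (a) The matrix $H$ maps the plane $V(\xi)$ into the line that annihilates $V'(\xi)$. So every $V(\xi)$ meets $\ker H$ nontrivially, and $\operatorname{rank}H\le2$. If the rank is two, the line $\ker H$ lies in every $V(\xi)$, contrary to Lemma 2.3.

If $H=b'b^T$ has rank one, then for each $\xi$ either $b$ annihilates $V(\xi)$ or $b'$ annihilates $V'(\xi)$. By analyticity in $\theta$, one of these alternatives holds for all $\xi$. The corresponding plane is then constant, again contrary to Lemma 2.3.

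(b) Here $Z=q$ for both matrices. Write $A=A_2$ and
$$
a=i\xi-(A_1)_{\nu\nu}^{-1}\big(q+i(A_1)_{\nu\xi}\big)\nu .
$$
By (2.5), the hypothesis says that $Ha\times(A+q)(i\xi+\nu)=0$. Each component of this identity has the form $P_0+P_1q=0$ with trigonometric polynomials $P_0,P_1$. By (2.3), $q$ is not rational, so $P_0=P_1=0$. The identity therefore remains true with $q$ replaced by $-q$. Replacing also $\xi$ by $-\xi$ turns $a$ into $-a$, and gives
$$
Ha\times(A-q)(i\xi-\nu)=0 .
$$

Suppose $Ha\not\equiv0$. Where $Ha\ne0$, the vectors $(A+q)(i\xi+\nu)$ and $(A-q)(i\xi-\nu)$ are linearly dependent. So are their half-sum $iA\xi+q\nu$ and half-difference $A\nu+iq\xi$. Taking the minor of the $\eta$ and $\nu$ components, and using analyticity, we find
$$
iA_{\eta\xi}A_{\nu\nu}=(iA_{\nu\xi}+q)A_{\eta\nu}\qquad\text{for all }\xi .
$$
As $q$ is not rational, $A_{\eta\nu}\equiv0$ and $A_{\eta\xi}\equiv0$. Thus $A$ is block diagonal with a scalar horizontal block, and $q$ is constant. This is a contradiction, so $Ha\equiv0$. The vectors $a$ span $\mathbb C^3$, because $a(A_1,\xi)+a(A_1,-\xi)$ is a nonzero multiple of $\nu$. Hence $H=0$. ∎

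We return to variable coefficients. Let a smooth surface $S$ divide a small neighbourhood $B$ into two sides $B^-$ and $B^+$. Suppose that $B\cap K=\emptyset$, and that $\varepsilon$ and $\mu$ are smooth up to $S$ from each side. The sources will lie in $B^-$.

Under (1.2), $g=(\det\mu)\mu^{-1}$ transforms as a Riemannian metric. Let $\Phi:Q=Q'\times(0,\delta)\to B^+$ be positively oriented boundary normal coordinates $y=(y',z)$ for $g$ on the side $B^+$. We identify $Q'\times\{0\}$ with a part of $S$, and pull back fields and coefficients by (1.2) without changing their names. In these coordinates
$$
\mu=\operatorname{diag}(T,t),\qquad T\in\mathbb R^{2\times2},\quad\det T=1 .\tag{2.6}
$$
A linear change of $y'$ makes $\mu=I$ at any prescribed point of $S$.

**Theorem 2.5.** *Assume that the scatterer is well posed. Fix $\xi$, a real $\chi\in C_c^\infty(Q')$ and $N\ge2$. For small $h>0$ there are smooth fields $\varphi_h$ on $\overline Q$ of two types, called electric and magnetic, that vanish near $\partial Q\setminus S$ and satisfy*
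$$
\varphi_h=e^{i\xi\cdot y/h}\big[\chi(y')W(y',z/h)+O(he^{-cz/h})\big],\qquad\|L\varphi_h\|_{L^2(Q)}\le Ch^N .
$$
*They have the following properties.*

1. *The profiles $W$ are smooth, decay exponentially and do not depend on $\chi$. At a point of $S$ where $\mu=I$, the two profiles form a basis of $\mathcal S(\varepsilon,\xi)$.*
2. *For the electric type, $W=a(\varepsilon,\xi)e^{-p_+(\varepsilon,\xi)s}$ and $\operatorname{curl}\varphi_h=O(he^{-cz/h})$.*
3. *For the magnetic type,*
$$
\operatorname{curl}\varphi_h=h^{-1}e^{i\xi\cdot y/h}\big[\chi\,\mu\,a(\mu,\xi)e^{-p_+(\mu,\xi)z/h}+O(he^{-cz/h})\big].
$$
4. *There are currents $J_h\in L^2(B^-)$ with $\|J_h\|_{L^2}\le Ch^{-3}$ and $\|\mathcal RJ_h-\varphi_h\|_{H(\operatorname{curl},Q)}\le Ch^N$.*

*In 2 and 3 the coefficients are evaluated at $(y',0)$. The same statements hold for $L^T$.*

*Proof.* Let $\mathcal A_l$ be the space of scalar or vector formal series $e^{i\xi\cdot y/h}\sum_{j\ge l}h^jv_j(y',s)$, with $s=z/h$. Here each $v_j$ is smooth, is supported in $\operatorname{supp}\chi$ with respect to $y'$, and decays exponentially in $s$ with all derivatives. Smooth coefficients act on $\mathcal A_l$ through their Taylor series in $z=hs$. Derivatives map $\mathcal A_l$ into $\mathcal A_{l-1}$, and $\partial_z:\mathcal A_{l+1}\to\mathcal A_l$ is bijective.

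Let $A$ be $\varepsilon$ or $\mu$. The leading part of $\operatorname{div}A\nabla$ is $h^{-2}A_{\nu\nu}(\partial_s+p_+)(\partial_s+p_-)$. On decaying profiles, $\partial_s+p_-$ is inverted by integration from infinity, and $\partial_s+p_+$ is inverted with a prescribed value at $s=0$. Solving order by order, for each $f\in\mathcal A_{l-2}$ we obtain $u\in\mathcal A_l$ with $\operatorname{div}A\nabla u=f$. The boundary value of $u$ can be taken to be $0$ or $h^l\chi e^{i\xi\cdot y/h}$.

If $F\in\mathcal A_l$ is divergence-free, then $X=(\partial_z^{-1}F_2,-\partial_z^{-1}F_1,0)$ satisfies $\operatorname{curl}X=F$. Define $\mathcal T_AF=X+\nabla u$, where $\operatorname{div}A\nabla u=-\operatorname{div}AX$ and $u$ has boundary value zero. Then
$$
\mathcal T_AF\in\mathcal A_{l+1},\qquad\operatorname{curl}\mathcal T_AF=F,\qquad\operatorname{div}(A\mathcal T_AF)=0 .
$$

We start the construction from one of two fields.

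- For the electric type, $E_0=\nabla u$, where $u\in\mathcal A_1$ solves $\operatorname{div}\varepsilon\nabla u=0$ with boundary value $h\chi e^{i\xi\cdot y/h}$.
- For the magnetic type, $E_0=\mathcal T_\varepsilon(\mu\nabla v)$, where $v\in\mathcal A_0$ solves $\operatorname{div}\mu\nabla v=0$ with boundary value $\chi e^{i\xi\cdot y/h}$.

In both cases $E_0\in\mathcal A_0$, $\operatorname{curl}\mu^{-1}\operatorname{curl}E_0=0$ and $\operatorname{div}\varepsilon E_0=0$. The leading profiles solve the frozen equations. They are independent, since exactly one of them gives a curl-free field. Now put
$$
E_{j+1}=\mathcal T_\varepsilon\big(\mu\,\mathcal T_\mu(\varepsilon E_j)\big).
$$
Then $E_j\in\mathcal A_{2j}$, $\operatorname{curl}E_{j+1}\in\mathcal A_{2j+1}$ and $\operatorname{curl}\mu^{-1}\operatorname{curl}E_{j+1}=\varepsilon E_j$. Hence $\sum_jk^{2j}E_j$ formally solves $LE=0$. Truncate this series after the power $h^{N+2}$ and multiply by a fixed cutoff in $z$ that equals one near $z=0$. This gives $\varphi_h$ with the stated estimates and properties 1–3.

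For property 4, extend $\varphi_h$ to $B^-$ as follows. In coordinates flattening $S$ on that side, take the horizontal field $\varphi_{h,t}(y',0)+zb(y')$, multiplied by a cutoff in $z$. The tangential block of $\mu^{-1}$ is invertible, so $b$ can be chosen to make $\nu\times\mu^{-1}\operatorname{curl}\varphi_h$ continuous across $S$. The trace $\nu\times\varphi_h$ is continuous by construction.

The extended field has compact support in $B$, and $L\varphi_h=J_h+r_h$, where $J_h$ and $r_h$ are the restrictions of $L\varphi_h$ to $B^-$ and $B^+$. The current $J_h$ involves at most three derivatives of the original field, so it is $O(h^{-3})$. Finally, $\mathcal RJ_h-\varphi_h=-\mathcal Rr_h$, and (2.1) completes the proof. ∎

## 3. The inverse problem

We now compare two well-posed scatterers $(\varepsilon_j,\mu_j,K_j)$, $j=1,2$. We say that they *have the same data* if their far-field patterns agree for all $\hat x$, $d$ and $p$.

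### 3.1. The interior transmission problem

We first move the sources from infinity to the interface.

**Lemma 3.1.** *Suppose the scatterers have the same data. Let $G\supset U$ be a domain disjoint from $K_1\cup K_2$ in which their coefficients agree. Assume that $L_1$ and $L_1^T$ have the unique continuation property in $G$. Then $\mathcal R_1J=\mathcal R_2J$ in $G$ for every current $J\in L^2(G)$.*

*Proof.* By Rellich's lemma, the scattered fields of plane waves agree in $U$. Let $J\in L^2(U)$. On a smaller ball containing the scatterers, the free-space field of $J$ is the $C^1$ limit of its expansion in vector spherical waves. Each term is a superposition of plane waves [5]. By continuous dependence, $\mathcal R_1J=\mathcal R_2J$ in $U$, and hence in $G$ by unique continuation.

For $J'\in L^2(G)$, the reciprocity relation in (2.1) now gives $\mathcal R_1^TJ'=\mathcal R_2^TJ'$ in $U$, and hence in $G$. A second use of reciprocity proves the lemma. ∎

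For symmetric $\varepsilon$, we say that $(\varepsilon,\mu)$ is *birefringent along $S$ at $x$* if the quadratic forms $\varepsilon(x)^{-1}$ and $\mu(x)^{-1}$ have non-proportional restrictions to $T_xS$. This property is invariant under (1.2). Where $\mu=I$, it says that
$$
q(\varepsilon,\xi)^2=(\det\varepsilon)\,\eta\cdot\varepsilon^{-1}\eta
$$
is not constant.

**Theorem 3.2.** *Let $S$, $B$ and $B^\pm$ be as in Section 2, with $B\cap K_1=B^-\cap K_2=\emptyset$. Suppose that the coefficients of both scatterers agree in $B^-$ and are smooth up to $S$ on each side where they are defined. Suppose also that $\mathcal R_1J=\mathcal R_2J$ in $B^-$ for all $J\in L^2(B^-)$.*

*(a) The side $B^+$ is not contained in $K_2$.*

*Assume from now on that $B\cap K_2=\emptyset$.*

*(b) If $\mu_1=\mu_2$ in $B^+$, then $(\varepsilon_1-\varepsilon_2)|_{B^+}$ vanishes to infinite order on $S$.*

*(c) Suppose that $\varepsilon_1,\varepsilon_2$ are symmetric in $B^+$, and that $(\varepsilon_1,\mu_1)|_{B^+}$ is birefringent along $S$ at every point. Let $\Phi_j$ be the normal coordinates of $\mu_j$, with the same parametrization of $S$. Then the pullbacks of $(\varepsilon_j,\mu_j)$ by $\Phi_j$ agree to infinite order at $z=0$.*

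*Proof.* Take $\varphi_h$ and $J_h$ from Theorem 2.5 for the first scatterer.

(a) If $B^+\subset K_2$, then $\nu\times\mathcal R_1J_h=\nu\times\mathcal R_2J_h=0$ on $S$. Choose the electric type, and let $\psi$ be $\chi\eta e^{-i\xi\cdot y/h}$ times a cutoff in $z$. By property 4 and the trace theorem,
$$
\Big|\int_{Q'}(\nu\times\varphi_h)\cdot\psi\,dy'\Big|\le Ch^N\|\psi\|_{H(\operatorname{curl},Q)}\le Ch^{N-1}.
$$
The integral tends to $i\int\chi^2$, which is a contradiction when $\chi\neq0$.

For (b) and (c), pull back the $j$th medium by $\Phi_j$. In case (b) we have $\Phi_1=\Phi_2$. The fields $E_j=\Phi_j^*\mathcal R_jJ_h$ solve the interior transmission problem
$$
\begin{cases}
L_1E_1=0,\qquad L_2E_2=0&\text{in }Q,\\
\nu\times(E_1-E_2)=0&\text{on }S,\\
\nu\times(\mu_1^{-1}\operatorname{curl}E_1-\mu_2^{-1}\operatorname{curl}E_2)=0&\text{on }S .
\end{cases}\tag{3.1}
$$
Let $\varphi_h'$ be a field from Theorem 2.5 for $L_2^T$, with frequency $-\xi$ and the same $\chi$. Put
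$$
\mathfrak b_j(E,\psi)=\int_Q\big(\operatorname{curl}\psi\cdot\mu_j^{-1}\operatorname{curl}E-k^2\psi\cdot\varepsilon_jE\big).
$$
The last condition in (3.1) gives $\mathfrak b_1(E_1,\varphi_h')=\mathfrak b_2(E_2,\varphi_h')$. The other boundary condition then gives
$$
(\mathfrak b_1-\mathfrak b_2)(E_1,\varphi_h')=\mathfrak b_2(E_2-E_1,\varphi_h')=\int_Q(E_2-E_1)\cdot L_2^T\varphi_h' .
$$
We have $\|E_j\|_{L^2(Q)}\le Ch^{-3}$ by (2.1). Using property 4, we conclude that
$$
\int_Q\operatorname{curl}\varphi_h'\cdot(\mu_1^{-1}-\mu_2^{-1})\operatorname{curl}\varphi_h-k^2\int_Q\varphi_h'\cdot(\varepsilon_1-\varepsilon_2)\varphi_h=O(h^{N-3}),\tag{3.2}
$$
where $N$ is arbitrary.

Suppose that along $S$, for some integers $n,m\geq0$,
$$
\mu_2-\mu_1=z^nM(y')+O(z^{n+1}),\qquad\varepsilon_1-\varepsilon_2=z^mH(y')+O(z^{m+1}).
$$
This holds with $n=m=0$. The substitution $z=hs$ shows that the second integral in (3.2) equals
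$$
h^{m+1}\Big[\int_{Q'}\chi^2\int_0^\infty s^m\,W'\cdot HW\,ds\,dy'+O(h)\Big],\tag{3.3}
$$
where $W$ and $W'$ are the profiles of $\varphi_h$ and $\varphi_h'$. The first integral is $O(h^{n+1})$ if at least one field is electric. If both are magnetic, the identity $\mu_2(\mu_1^{-1}-\mu_2^{-1})\mu_1=\mu_2-\mu_1$ shows that it equals
$$
h^{n-1}\Big[\int_{Q'}\chi^2\,\frac{n!\;a'\cdot Ma}{(p+p')^{n+1}}\,dy'+O(h)\Big].\tag{3.4}
$$
Here $a=a(\mu_1,\xi)$ and $a'=a(\mu_2,-\xi)$, with corresponding roots $p$ and $p'$. Since $\chi$ is arbitrary, whenever (3.2) forces one of these leading integrals to vanish, its integrand in $y'$ vanishes pointwise. We fix a point of $S$ and choose $y'$ so that $\mu_1=I$ there.

(b) The first integral in (3.2) is absent. Thus, at the fixed point,
$$
\int_0^\infty s^m\,W'\cdot HW\,ds=0\tag{3.5}
$$
for all $W\in\mathcal S(\varepsilon_1,\xi)$ and $W'\in\mathcal S(\varepsilon_2^T,-\xi)$. Both spaces are invariant under $\partial_s$. Apply (3.5) to $(\partial_sW',W)$ and to $(W',\partial_sW)$, add, and integrate by parts. For $m\geq1$ this gives (3.5) with $m-1$ in place of $m$. For $m=0$ it gives
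$$
W'(0)\cdot HW(0)=0 .\tag{3.6}
$$
So (3.6) holds for every $m$, and Lemma 2.4(a) yields $H=0$. The point was arbitrary, and induction on $m$ proves (b).

(c) We distinguish two cases.

*Case $n\le m+1$.* With two magnetic fields, (3.4) is of lower order in $h$ than (3.3). Hence $a'\cdot Ma=0$ for all $\xi$.

If $n=0$, then (2.4) gives $Z(\mu_1,\xi)=Z(\mu_2,\xi)$. In the notation (2.6), this means $t_1T_1=t_2T_2$. Taking determinants gives $t_1=t_2$, and so $M=0$.

If $n\ge1$, write $M=\operatorname{diag}(\dot T,\dot t)$. Then $\xi\cdot\dot T\xi+\dot t=0$ for all $\xi$, while $\det T_1=\det T_2=1$ gives $\operatorname{tr}\dot T=0$. Again $M=0$.

*Case $n\ge m+2$.* Now $\mu_2=\mu_1=I$ at the fixed point. Take $\varphi_h$ electric. The first integral in (3.2) is $o(h^{m+1})$, so (3.5) holds for the electric profile $W$ and all $W'$. The electric profile spans a space invariant under $\partial_s$. As before, we obtain
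$$
W'\cdot Ha(\varepsilon_1,\xi)=0\qquad\text{for all }W'\in V(\varepsilon_2,-\xi).
$$
The matrices $\varepsilon_1$ and $\varepsilon_2$ have the same function $q$ at the fixed point. For $m\ge1$ they are equal. For $m=0$ this follows from (2.4) by taking $W'=a(\varepsilon_2,-\xi)$. By birefringence $q$ is not constant, so Lemma 2.4(b) gives $H=0$.

The first case increases $n$ and the second increases $m$. Repeating these steps sends both to infinity, which proves (c). ∎

### 3.2. Uniqueness of the inverse problem

When both tensors are unknown, we work with the following class.

**Assumption 3.3.** There is a bounded domain $D$ with connected real-analytic boundary such that $\varepsilon=\mu=I$ outside $\overline D$, and $K=\emptyset$. In $D$, the tensors are symmetric and extend analytically to a neighbourhood of $\overline D$. Their interior limits are birefringent along $\partial D$ at one point at least.

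If $\varepsilon(x)$ is not a multiple of $\mu(x)$, birefringence at $x$ fails for at most six tangent planes. Indeed, a nonzero form $\varepsilon^{-1}-\lambda\mu^{-1}$ that vanishes on a plane is singular. This allows at most three values of $\lambda$, with at most two planes for each.

**Theorem 3.4.** *Let two scatterers have the same data at a fixed wave number $k>0$.*

*(i) Suppose both are piecewise analytic and $\mu_1=\mu_2$ outside $K_1\cup K_2$. Then $K_1=K_2$, and $\varepsilon_1=\varepsilon_2$ almost everywhere outside this set.*

*(ii) Suppose both satisfy Assumption 3.3, with domains $D_1$ and $D_2$. Then $D_1=D_2=:D$, and there is an analytic diffeomorphism $F$ of $\overline D$, equal to the identity on $\partial D$, such that*
$$
\varepsilon_2=F_*\varepsilon_1,\qquad\mu_2=F_*\mu_1\qquad\text{in }D .
$$

*(iii) Suppose both are well posed. Let $D_j\supset K_j$ be bounded open sets with smooth boundary and connected exterior, with $\varepsilon_j=\mu_j=I$ outside $\overline{D_j}$. In an interior collar of $\partial D_j$, assume that $\mu_j=I$ and that $\varepsilon_j$ is smooth up to the boundary. Assume that $\varepsilon_j-I$ does not vanish to infinite order at the points of a dense subset of $\partial D_j$. Then $D_1=D_2$, and all interior derivatives of $\varepsilon_1$ and $\varepsilon_2$ agree on the common boundary.*

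*Proof.* **(i)** Let $\Sigma$ be the union of the two sets in Definition 2.1, and let $\Sigma'$ be its exceptional set. Consider the open set of points outside $K_1\cup K_2\cup\Sigma'$ near which $\varepsilon_1=\varepsilon_2$ almost everywhere. Let $G$ be its unbounded component. By Lemma 2.2, Lemma 3.1 applies to $G$.

We claim that $G$ is closed in the connected set $X_1=\mathbb R^3\setminus(K_1\cup\Sigma')$. Let $x\in\overline G\cap X_1$, and let $B$ be a small neighbourhood of $x$ disjoint from $K_1\cup\Sigma'$.

If $x\notin\Sigma$, take $B$ connected and disjoint from $\Sigma$. It meets $G$ and misses $\partial K_2$, so it misses $K_2$. The two permittivities are analytic in $B$ and agree on an open subset. Hence $B\subset G$.

If $x\in\Sigma$, take $B$ so that $S=\Sigma\cap B$ divides it into two connected sides. One of them, which we call $B^-$, meets $G$. The preceding argument gives $B^-\subset G$. The other side $B^+$ is either contained in $K_2$ or disjoint from it, and Theorem 3.2(a) excludes the first possibility. Since $K_2$ is the closure of its interior, $B\cap K_2=\emptyset$. By Theorem 3.2(b) and analyticity, $\varepsilon_1=\varepsilon_2$ in $B^+$. Again $B\subset G$.

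This proves the claim, so $G=X_1$. By symmetry, $G=\mathbb R^3\setminus(K_2\cup\Sigma')$ as well. Both conclusions follow.

**(ii), (iii): determination of the domain.** Let $G$ be the unbounded component of $\mathbb R^3\setminus(\overline{D_1}\cup\overline{D_2})$. Both media are vacuum in $G$, so Lemma 3.1 applies. If $\partial G\subset\overline{D_1}\cap\overline{D_2}$, then $G$ is open and closed in each connected exterior $\mathbb R^3\setminus\overline{D_j}$, and so $D_1=D_2$.

Otherwise, after relabelling, there is a point of $\partial G\cap\partial D_1$ outside $\overline{D_2}$. Choose a neighbourhood $B$ of this point disjoint from $\overline{D_2}\cup K_1$, with $B^+=B\cap D_1$ and $B^-=B\setminus\overline{D_1}\subset G$. The second medium is vacuum throughout $B$.

In case (iii), Theorem 3.2(b) says that $\varepsilon_1-I$ vanishes to infinite order on $B\cap\partial D_1$, contrary to the hypothesis. In case (ii), birefringence holds on an open dense subset of $\partial D_1$, by analyticity and connectedness. Applying Theorem 3.2(c) on a piece of that subset would make the vacuum birefringent, which is false.

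Thus $D_1=D_2=:D$ in both cases. One more application of Theorem 3.2(b), now along $\partial D$, finishes the proof of (iii).

**(ii): determination of the tensors.** The normal coordinates $\Phi_j:\partial D\times[0,\delta)\to\overline D$ of the metrics $g_j=(\det\mu_j)\mu_j^{-1}$ are analytic. By Theorem 3.2(c), the pulled-back coefficients agree to infinite order on an open part of $\partial D$. They therefore agree on the whole connected collar. So $F_0=\Phi_2\circ\Phi_1^{-1}$ fixes $\partial D$ and carries $(\varepsilon_1,\mu_1)$ to $(\varepsilon_2,\mu_2)$ near $\partial D$.

Call an orientation-preserving analytic diffeomorphism $f$ between subdomains of $D$ a *matching* if
$$
f_*(\varepsilon_1,\mu_1)=(\varepsilon_2,\mu_2),\qquad f^*\mathcal R_2J=\mathcal R_1J\quad\text{for all currents }J\in L^2(U).\tag{3.7}
$$
The fields $F_0^*\mathcal R_2J$ and $\mathcal R_1J$ solve the same equation in the collar and have the same tangential Cauchy data on $\partial D$. Extending their difference by zero and using Lemma 2.2, we see that $F_0$ is a matching.

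*Step 1: approximation.* Let $O$ be the union of two balls with disjoint closures in $D$. We show that every solution $E$ of $L_jE=0$ near $\overline O$ is an $L^2(O)$ limit of fields $\mathcal R_jJ$ with $J\in L^2(U)$.

Suppose $J'\in L^2(O)$ annihilates all these fields. By (2.1), $\mathcal R_j^TJ'$ vanishes in $U$. By Lemma 2.2, it vanishes outside $\overline O$. Integration by parts gives
$$
\int J'\cdot E=\int\mathcal R_j^TJ'\cdot L_jE=0,
$$
and the assertion follows from the Hahn–Banach theorem.

*Step 2: two matchings agree wherever both are defined.* Suppose $f(x)\ne f'(x)$, and take $O$ to consist of small disjoint balls around these two points. Let $E$ be the total field of a plane wave for the second medium near $f(x)$, and let $E=0$ near $f'(x)$. A total field vanishes on no open set, by Lemma 2.2 and the radiation condition.

Approximate $E$ as in Step 1. Near $x$ we have $f^*\mathcal R_2J=\mathcal R_1J=f'^*\mathcal R_2J$. Passing to the limit gives $f^*E=0$ near $x$, a contradiction. The same argument, with the media exchanged, applies to the inverses of two matchings.

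*Step 3: continuation.* By Step 2, all matchings together define an injective analytic map $F$ on a nonempty open set $\Omega\subset D$. We show that $\Omega$ is closed in $D$. Let $x_n\in\Omega$ converge to $x\in D$, and put $y_n=F(x_n)$.

The points $y_n$ stay away from $\partial D$. Otherwise, along a subsequence, Step 2 would give $x_n=F_0^{-1}(y_n)$, and these points would approach $\partial D$. Consequently the injectivity radii of $(D,g_1)$ at $x_n$ and of $(D,g_2)$ at $y_n$ exceed some $r>0$.

By (3.7), $F$ is a local isometry. Near $x_n$ it therefore equals
$$
\exp_{y_n}\circ\,DF(x_n)\circ\exp_{x_n}^{-1}.
$$
This formula defines an analytic diffeomorphism between geodesic balls of radius $r$. The identities (3.7) persist on these balls by analyticity, so the diffeomorphism is a matching. For large $n$ its domain contains $x$. Hence $x\in\Omega$, and $\Omega=D$.

Exchanging the media shows that $F$ is onto. Since $F=F_0$ near $\partial D$, it extends analytically to $\overline D$ and fixes the boundary. This proves (ii). ∎

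**Remark 3.5.** Taking $\mu\equiv I$ in (i), one frequency determines all nine complex entries of a piecewise analytic permittivity. The interfaces are unknown and may be flat. In (ii), the diffeomorphism cannot be removed, by (1.2). In (iii), the hypothesis holds whenever $\varepsilon_j\ne I$ on a dense subset of $\partial D_j$, whatever the signs of the contrast.

Two cases are not settled here. We do not determine smooth non-analytic tensors in the interior. When both tensors are unknown, we make no claim if birefringence fails along the entire boundary.
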